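\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\PP}{\mathbf{P}}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\area}{area}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{Remarks}
\newtheorem{question}[thm]{Question}

\begin{document}

\begin{center}
\Large
\textbf{Mapping congruence ball quotients onto curves}
\normalsize
\end{center}
\begin{center}
Claude\\
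Autonomous unpublished manuscript
\end{center}

\vspace{.5cm}

\emph{Abstract.}
We prove that a congruence quotient of the complex ball of dimension $n \geq 5$ has no non-constant holomorphic map to a curve of genus $g \geq 2$. In dimensions $2$, $3$ and $4$, such a map forces $g \leq 35$, $g \leq 3$ and $g=2$ respectively, whatever the level and the number field. Hence no congruence lattice in $\PU(n,1)$, $n \geq 2$, has a free quotient of rank $36$, and none has a non-abelian free quotient when $n \geq 5$. We also treat fibrations with multiple fibres, with applications to commutator subgroups and to actions on trees.

\vspace{.5cm}

By a theorem of Kazhdan \cite{kazhdan}, the compact quotients of the unit ball $\B^n \subset \C^n$ attached to Hermitian forms have congruence covers with non-zero first Betti number. For their real hyperbolic counterparts, Lubotzky \cite{lubotzky} proved much more: the fundamental group of some finite cover maps onto a non-abelian free group. For a compact Kähler manifold $X$, the existence of such a quotient of $\pi_1(X)$ is equivalent to that of a non-constant holomorphic map
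\begin{equation}\label{pencil}
f : X \longrightarrow Y
\end{equation}
to a compact Riemann surface of genus $g \geq 2$ (see \cite{py}). Livné \cite{livne} found ball quotients of dimension $2$ carrying such maps. Deraux \cite{deraux} gave an example in dimension $3$, and pointed out the lack of any method for producing fibrations in higher dimension. Pulling back unramified covers of $Y$ in these examples, one obtains arithmetic ball quotients for which $g$ is arbitrarily large. In the other direction, Koziarz and Mok \cite{km} proved that $f$ is never a submersion when $X$ is a compact ball quotient of dimension $n \geq 2$. For certain congruence quotients attached to division algebras, $f$ cannot exist because the first Betti number vanishes \cite{rogawski,clozel}. In view of Kazhdan's theorem, this last obstruction leaves the following problem open:

\begin{center}
\emph{How large can $n$ and $g$ be when $X$ is a congruence quotient of $\B^n$, $n \geq 2$?}
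\end{center}

In Section \ref{boundedness} we prove that both are bounded: one always has $n \leq 4$ and $g \leq 35$. This holds for compact and non-compact quotients of all arithmetic types. The point is that a map (\ref{pencil}) forces the first Laplace eigenvalue of $X$ to be smaller than that of $Y$, while the former is large by a theorem of Bergeron and Clozel \cite{bc}. The idea of playing an automorphic spectral gap against eigenvalue bounds for Riemann surfaces goes back to Zograf \cite{zograf} and Abramovich \cite{abramovich}, who applied it to modular curves. Section \ref{groups} deals with orbifold targets and with the consequences for lattices, and Section \ref{questions} lists some problems that remain.

\section{A boundedness result}\label{boundedness}

Let $E$ be a CM field with maximal totally real subfield $K$. Let $G$ be the unitary group over $K$ of a central simple $E$-algebra with an involution of the second kind. Assume that $G$ is isomorphic to $\U(n,1)$ at one real place of $K$ and is compact at the others. Unitary groups of Hermitian forms correspond to matrix algebras.

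\begin{definition}
A lattice $\Gamma \subset \PU(n,1)$ is a \emph{congruence lattice} if, for some $G$ as above, it contains the image of a congruence subgroup of $G(K)$. We then call $\Gamma \backslash \B^n$ a \emph{congruence ball quotient}.
\end{definition}

\begin{thm}\label{thm main}
Let $X$ be a congruence ball quotient of dimension $n \geq 2$, and suppose that there is a non-constant holomorphic map from $X$ to a compact Riemann surface of genus $g \geq 2$. Then $n \leq 4$. Moreover,
\begin{equation*}
g \leq 35 \textrm{ if } n=2, \qquad g \leq 3 \textrm{ if } n=3, \qquad g=2 \textrm{ if } n=4.
\end{equation*}
\end{thm}

We give $\B^n$ its invariant metric of holomorphic sectional curvature $-1$. The Laplacian, taken to be non-negative, is
\begin{equation}\label{laplacian}
\Delta = -(1-|z|^2) \sum_{i,j} (\delta_{ij}-z_i \bar z_j) \frac{\partial^2}{\partial z_i \partial \bar z_j}.
\end{equation}
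In particular $\D=\B^1$ is the hyperbolic plane. If $M$ is a quotient of $\B^n$ of finite volume, we denote by $\lambda_1(M)$ the bottom of the spectrum of $\Delta$ on the orthogonal complement of the constants in $L^2(M)$. Since $M$ is complete, every bounded real Lipschitz function $h$ on $M$ satisfies
\begin{equation}\label{poincare}
\lambda_1(M) \left( \int_M h^2 - \frac{1}{\operatorname{vol}(M)} \Bigl(\int_M h\Bigr)^2 \right) \leq \int_M |\nabla h|^2.
\end{equation}

By a \emph{hyperbolic orbifold} we mean a quotient $O=\Lambda \backslash \D$, where $\Lambda \subset \PU(1,1)$ is a cocompact lattice. Its area is $2\pi |\chi(O)|$, where $\chi(O)$ is the orbifold Euler characteristic. Smooth functions on $O$ are $\Lambda$-invariant smooth functions on $\D$. We say that $\Gamma \backslash \B^n$ \emph{dominates} $O$ if there is a non-constant holomorphic map $F : \B^n \to \D$ which is equivariant for some homomorphism $\Gamma \to \Lambda$. This property passes to subgroups of finite index in $\Gamma$. Every map (\ref{pencil}) lifts to such an $F$, with $O=Y$.

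We will use two known estimates. First, let $\Gamma$ be the image of a congruence subgroup of $G(K)$, assume that it is torsion-free, and put $X=\Gamma \backslash \B^n$. Bergeron and Clozel \cite[Théorème 2.1, with $p=q=0$]{bc} proved that the spectrum of $4\Delta$ on $L^2(X)$ is contained in
\begin{equation*}
\bigl\{ n^2-(n-2k)^2 : k \in \Z,\ 0 \leq k \leq n/2 \bigr\} \cup \Bigl[ n^2-\Bigl(\frac{N^2-1}{N^2+1}\Bigr)^2, \infty \Bigr), \qquad N=n+1.
\end{equation*}
Their result covers non-compact $X$ and the continuous spectrum. The factor $4$ appears because their metric has holomorphic sectional curvature $-4$. As $n^2-1 \geq 4(n-1)$ for $n \geq 3$, we get
\begin{equation}\label{gap}
\lambda_1(X) \geq \frac{21}{25} \quad \textrm{if } n=2, \qquad \lambda_1(X) \geq n-1 \quad \textrm{if } n \geq 3.
\end{equation}
Second, Yang and Yau \cite{yy} proved that $\lambda_1(Y) \area(Y) \leq 8\pi d$ whenever the compact Riemann surface $Y$ has a holomorphic map of degree $d \geq 1$ to $\PP^1$. In genus $g$ there is always such a map with $d \leq \lfloor (g+3)/2 \rfloor$. For the hyperbolic metric this gives
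\begin{equation}\label{yangyau}
\lambda_1(Y) \leq \frac{2}{g-1} \Bigl\lfloor \frac{g+3}{2} \Bigr\rfloor.
\end{equation}

Theorem \ref{thm main} will follow from these estimates and the next two results, in which arithmeticity plays no role.

\begin{thm}\label{thm comparison}
Let $\Gamma \subset \PU(n,1)$ be a torsion-free lattice, with $n \geq 2$. If $X=\Gamma \backslash \B^n$ dominates a hyperbolic orbifold $O$, then $\lambda_1(X) < \lambda_1(O)$.
\end{thm}

\begin{pro}\label{pro area}
Let $O=\Lambda \backslash \D$ be a hyperbolic orbifold with $\lambda_1(O) \geq 21/25$, and let $e \geq 1$ be the order of the stabilizer in $\Lambda$ of a point of $\D$. Then $e \, |\chi(O)| < 69$.
\end{pro}

\begin{proof}[Proof of Theorem \ref{thm main}]
Let $Y$ be the target. After passing to a finite cover of $X$, we may assume that $\Gamma$ is torsion-free and is the image of a congruence subgroup of $G(K)$. Theorem \ref{thm comparison} and (\ref{gap}) give $\lambda_1(Y)>21/25$. By Proposition \ref{pro area} we have $2g-2<69$, that is $g \leq 35$. If $n \geq 3$, then Theorem \ref{thm comparison}, (\ref{gap}) and (\ref{yangyau}) give
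\begin{equation*}
n-1 < \frac{2}{g-1} \Bigl\lfloor \frac{g+3}{2} \Bigr\rfloor.
\end{equation*}
The right-hand side equals $4$ for $g=2$, equals $3$ for $g=3$, and is at most $2$ for $g \geq 4$. So either $g=2$ and $n \leq 4$, or $g=3$ and $n=3$.
\end{proof}

The proof of Theorem \ref{thm comparison} needs a strict form of the Schwarz lemma. For a holomorphic map $F : \B^n \to \D$, let $u$ be the square of the operator norm of $dF$ for the invariant metrics. Writing $F_i=\partial F/\partial z_i$, we have
\begin{equation}\label{def u}
u = \frac{(1-|z|^2) \bigl( \sum_i |F_i|^2 - |\sum_i z_i F_i|^2 \bigr)}{(1-|F|^2)^2}.
\end{equation}
For maps equivariant under a cocompact lattice, the case $u \equiv 1$ is already excluded in \cite{km}. The following argument requires no group action.

\begin{lem}\label{lem schwarz}
We have $u \leq 1$ on $\B^n$. If $n \geq 2$, then $u<1$ almost everywhere.
\end{lem}

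\begin{proof}
Composing with automorphisms of $\B^n$ and $\D$, it suffices to prove that $u(0) \leq 1$ when $F(0)=0$. This is the classical Schwarz lemma, applied on each complex line through the origin.

Let $n \geq 2$. Since $u$ is real analytic, it remains to show that $u$ is not identically $1$. Suppose that it is. We may assume that $F(0)=0$ and, after a unitary change of coordinates, that $dF(0)=dz_1$. By (\ref{def u}),
\begin{equation}\label{identity}
(1-|F|^2)^2 = (1-|z|^2) \Bigl( \sum_i |F_i|^2 - \Bigl|\sum_i z_i F_i\Bigr|^2 \Bigr).
\end{equation}
Expand both sides as power series in $z$ and $\bar z$, and keep the terms free of $\bar z$. This gives $1=F_1$. Hence $F(z)=z_1+H(z')$, where $z'=(z_2,\ldots,z_n)$. Fix $z'$ with $0<|z'|<1$. Both sides of (\ref{identity}) are now polynomials in $z_1$ and $\bar z_1$, so they agree for all $z_1 \in \C$. The right-hand side vanishes on a circle of radius $\sqrt{1-|z'|^2}$. The zero set of the left-hand side is the circle $|z_1+H(z')|=1$, which has radius $1$. This is a contradiction.
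\end{proof}

\begin{proof}[Proof of Theorem \ref{thm comparison}]
Let $F : \B^n \to \D$ be non-constant, holomorphic and equivariant. The function $u$ descends to $X$, and so does $\psi \circ F$ for every smooth real function $\psi$ on $O$. Since $F$ is holomorphic, the chain rule, (\ref{laplacian}) and (\ref{def u}) give
\begin{equation}\label{chain}
|\nabla (\psi \circ F)|^2 = u \cdot (|\nabla \psi|^2 \circ F), \qquad \Delta(\psi \circ F) = u \cdot ((\Delta \psi) \circ F).
\end{equation}
These are the usual identities for harmonic morphisms \cite{fuglede}. By Lemma \ref{lem schwarz} and the compactness of $O$, the function $\psi \circ F$, its gradient and its Laplacian are bounded.

We first show that every such $\psi$ satisfies
\begin{equation}\label{pushforward}
\int_X u \cdot (\psi \circ F) = \kappa \int_O \psi, \qquad \textrm{where } \kappa = \frac{1}{\area(O)} \int_X u > 0.
\end{equation}
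This is clear for constant $\psi$, so assume that $\int_O \psi=0$. Then $\psi=\Delta \psi_1$ for some smooth function $\psi_1$ on $O$. By (\ref{chain}), the left-hand side of (\ref{pushforward}) is $\int_X \Delta(\psi_1 \circ F)$. Fix $x_0 \in X$ and let $\eta_R(x)=\max(0,1-d(x,x_0)/R)$. This function is Lipschitz with compact support, so
\begin{equation*}
\Bigl| \int_X \eta_R \, \Delta(\psi_1 \circ F) \Bigr| = \Bigl| \int_X \langle \nabla \eta_R, \nabla(\psi_1 \circ F) \rangle \Bigr| \leq \frac{\operatorname{vol}(X)}{R} \sup_O |\nabla \psi_1|.
\end{equation*}
Letting $R \to \infty$, we obtain (\ref{pushforward}) by dominated convergence.

Now put $\lambda=\lambda_1(O)$, and let $\varphi$ be a real eigenfunction on $O$ with eigenvalue $\lambda$. Let $c$ be the mean of $\varphi \circ F$ over $X$, and put $h=\varphi \circ F-c$. Using (\ref{chain}), (\ref{pushforward}) and $\int_O \varphi=0$, we find
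\begin{equation*}
\int_X |\nabla h|^2 = \kappa \int_O |\nabla \varphi|^2 = \kappa \lambda \int_O \varphi^2 \leq \kappa \lambda \int_O (\varphi-c)^2 = \lambda \int_X u h^2.
\end{equation*}
In particular $h$ is not identically zero, so Lemma \ref{lem schwarz} gives $\int_X u h^2 < \int_X h^2$. As $h$ has mean zero, (\ref{poincare}) yields $\lambda_1(X)<\lambda$.
\end{proof}

The right-hand side of (\ref{yangyau}) always exceeds $1$, which is why Proposition \ref{pro area} is needed when $n=2$. It is an explicit variant of the bounds of Huber \cite{huber} and Cheng \cite{cheng}, and like them it uses an eigenfunction of a disc.

\begin{proof}[Proof of Proposition \ref{pro area}]
We may assume that the given point is $0$. Let $\Lambda_0$ be its stabilizer, and put $t=1/(1-|z|^2)$. For a function $\psi(t)$ on $\D$, the area element is $4\pi \, dt$, and
\begin{equation*}
|\nabla \psi|^2 = t(t-1) \psi'(t)^2, \qquad \Delta \psi = -\bigl( t(t-1) \psi'(t) \bigr)'.
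\end{equation*}
Let $\Omega$ be the disc $\{t<16\}$ and $\mu$ its first Dirichlet eigenvalue. The test function $t^{-1/2}-1/4$ gives
\begin{equation*}
\mu \leq \frac{\frac14 \int_1^{16} (t-1) t^{-2} \, dt}{\int_1^{16} (t^{-1/2}-\frac14)^2 \, dt} = \frac{\log 16-\frac{15}{16}}{4 \bigl(\log 16-\frac{33}{16}\bigr)} < 0.647.
\end{equation*}
Let $\varphi \geq 0$ be a corresponding eigenfunction, extended by zero outside $\Omega$. It is radial. The function $w=\log(16/t)$ vanishes on $\partial \Omega$ and satisfies $\Delta w=1$. Hence $\int_\Omega |\nabla w|^2=\int_\Omega w=4\pi(15-\log 16)$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{mass}
\Bigl( \int_\Omega \varphi \Bigr)^2 = \Bigl( \int_\Omega \langle \nabla \varphi, \nabla w \rangle \Bigr)^2 \leq 4\pi (15-\log 16) \, \mu \int_\Omega \varphi^2.
\end{equation}

The locally finite sum $\Phi=\sum_{\gamma \in \Lambda_0 \backslash \Lambda} \varphi \circ \gamma$ is a non-negative Lipschitz function on $O$. Unfolding gives
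\begin{equation}\label{unfold}
\int_O \Phi = \frac1e \int_\Omega \varphi, \qquad \int_O \Phi^2 = \frac1e \int_\Omega \varphi \Phi \geq \frac1e \int_\Omega \varphi^2.
\end{equation}
The outward normal derivative of $\varphi$ along $\partial \Omega$ is non-positive, so Green's formula gives
\begin{equation*}
\int_O |\nabla \Phi|^2 = \frac1e \int_\Omega \langle \nabla \varphi, \nabla \Phi \rangle \leq \frac{\mu}{e} \int_\Omega \varphi \Phi = \mu \int_O \Phi^2.
\end{equation*}
We apply (\ref{poincare}) to $\Phi$, using $\lambda_1(O) \geq 0.84$, and then use (\ref{unfold}) and (\ref{mass}). We obtain
\begin{equation*}
\Bigl( 1-\frac{\mu}{0.84} \Bigr) \area(O) \leq \frac{(\int_O \Phi)^2}{\int_O \Phi^2} \leq \frac{4\pi (15-\log 16) \mu}{e}.
\end{equation*}
Since $15-\log 16<12.23$, it follows that
\begin{equation*}
e \, |\chi(O)| < \frac{2 \cdot 12.23 \cdot 0.647 \cdot 0.84}{0.84-0.647} < 69. \qedhere
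\end{equation*}
\end{proof}

\section{Free quotients, multiple fibres and actions on trees}\label{groups}

Theorem \ref{thm main} has the following consequence for the lattices themselves.

\begin{cor}\label{cor free}
Let $\Gamma \subset \PU(n,1)$ be a congruence lattice which maps onto a free group of rank $r$. Then $r \leq 35$ if $n=2$, $r \leq 3$ if $n=3$, $r \leq 2$ if $n=4$, and $r \leq 1$ if $n \geq 5$.
\end{cor}

\begin{proof}
Assume that $n \geq 2$ and $r \geq 2$, and let $F_r$ be the free quotient. A subgroup of finite index in $F_r$ is free of rank at least $r$, so we may assume that $\Gamma$ is torsion-free. Then $X=\Gamma \backslash \B^n$ is a smooth quasi-projective variety. Let $V$ be the subvariety of $\Hom(\Gamma,\C^\times)$ formed by the characters $\xi$ with $H^1(\Gamma,\C_\xi) \neq 0$. By a theorem of Arapura \cite[Section V]{arapura}, every positive-dimensional component of $V$ through the trivial character has the form $f^* \Hom(\pi_1(Y),\C^\times)$. Here $f : X \to Y$ is a surjective morphism to a smooth curve, not necessarily compact, of negative Euler characteristic.

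For every character $\xi$ of $F_r$, the space $H^1(F_r,\C_\xi)$ is non-zero and injects into $H^1(\Gamma,\C_\xi)$. The torus $\Hom(F_r,\C^\times)$ is therefore contained in such a component. Taking tangent spaces, we see that the image $W$ of $H^1(F_r,\C)$ in $H^1(X,\C)$ lies in $f^* H^1(Y,\C)$.

The Baily--Borel compactification of $X$ is projective and adds finitely many points. Since $n \geq 2$, a general complete intersection curve in it is contained in $X$ and is not contracted by $f$. Hence $Y$ is compact, of genus $g \geq 2$, and $f^*$ is injective on $H^1(Y,\C)$ and $H^2(Y,\C)$. The cup product vanishes on $W$ because $H^2(F_r,\C)=0$. Thus $W$ comes from an isotropic subspace of $H^1(Y,\C)$ of dimension $r$, and so $r \leq g$. We conclude by Theorem \ref{thm main}.
\end{proof}

A fibration over a curve of genus $0$ or $1$ may have enough multiple fibres for its base to be a hyperbolic orbifold. Some finite cover of $X$ then maps onto a curve of genus at least $2$. This cover need not be a congruence quotient, so Theorem \ref{thm main} does not apply to it. We apply Theorem \ref{thm comparison} to the orbifold instead.

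\begin{pro}\label{pro orbifolds}
Let $O$ be a hyperbolic orbifold dominated by a congruence ball quotient of dimension $n \geq 2$. Then the signature of $O$ (its genus and the orders of its cone points) belongs to a fixed finite set, and $n$ satisfies the bound in Table \ref{table}. In particular $n \leq 45$.
\end{pro}

\begin{table}[h!]
\begin{tabular}{l|c|c|c}
Type of $O$ & $k$ & Upper bound for $\lambda_1(O)$ & Bound for $n$ \\
\hline
genus $\geq 1$ & $1$ & $5+\sqrt{13}$ & $n \leq 9$ \\
genus $0$, at least four cone points & $2$ & $16$ & $n \leq 16$ \\
triangle $(p,q,r)$ with $p,q,r \geq 3$ & $3$ & $14+\sqrt{88}$ & $n \leq 24$ \\
triangle $(2,q,r)$ with $q,r \geq 4$ & $4$ & $(37+\sqrt{601})/2$ & $n \leq 31$ \\
triangle $(2,3,r)$ & & $44.89$ & $n \leq 45$
\end{tabular}
\medskip
\caption{Dimensions of congruence ball quotients dominating $O$}\label{table}
\end{table}

\begin{proof}
We pass to a cover to which (\ref{gap}) applies. Theorem \ref{thm comparison} gives $\lambda_1(O)>21/25$. By Proposition \ref{pro area} we have $|\chi(O)|<69$, which bounds the genus and the number of cone points. The same proposition bounds their orders, because $|\chi(O)| \geq 1/42$.

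For the table we may assume that $n \geq 3$, so that $n-1<\lambda_1(O)$. We use two results of Kravchuk, Mazá\v{c} and Pal \cite{kmp}; see also Bonifacio \cite{bonifacio}. By \cite[Theorem 1.1]{kmp}, every hyperbolic orbifold has $\lambda_1<44.89$. This gives the last row. By \cite[Section 2]{kmp}, if $\D$ carries a non-zero $\Lambda$-invariant holomorphic $k$-differential with $k \geq 1$, then $\lambda_1(O)$ is at most the larger root of
\begin{equation*}
x^2-(9k+1)x+12k^2.
\end{equation*}
In positive genus such a differential exists for $k=1$. In genus $0$, with cone points of orders $e_i$, it exists if and only if $\sum_i \lfloor k(1-1/e_i) \rfloor \geq 2k$. This condition holds in the second, third and fourth rows for the indicated values of $k$. The five rows cover all hyperbolic orbifolds.
\end{proof}

Call an action on a simplicial tree $T$ \emph{elementary} if it has a finite orbit in $T \cup \partial T$. Such an action fixes a point, fixes an end, or preserves a line. A group has Serre's property (FA) if each of its actions on a tree fixes a point. Stover \cite{stover} proved (FA) in dimension $2$ for the Picard modular group over the Eisenstein integers and for congruence lattices attached to division algebras.

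\begin{cor}\label{cor trees}
Let $\Gamma \subset \PU(n,1)$ be a cocompact congruence lattice.
\begin{enumerate}
\item[(a)] If $n \geq 10$, then the commutator subgroup of $\Gamma$ is finitely generated.
\item[(b)] If $n \geq 17$, then every action of $\Gamma$ on a simplicial tree is elementary. In particular $\Gamma$ has property (FA) unless it maps onto $\Z$ or onto the infinite dihedral group.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\Gamma_1 \subset \Gamma$ be a torsion-free congruence lattice, and put $X=\Gamma_1 \backslash \B^n$. This is a compact Kähler manifold.

(a) Suppose that $[\Gamma_1,\Gamma_1]$ is not finitely generated. By \cite{bns}, some non-zero class in $H^1(X,\R)$ lies outside the Bieri--Neumann--Strebel invariant of $\Gamma_1$. By Delzant's theorem \cite{delzant}, such a class is pulled back by a holomorphic fibration of $X$ onto a hyperbolic orbifold, which necessarily has positive genus. This contradicts the first row of Table \ref{table}. So $[\Gamma_1,\Gamma_1]$ is finitely generated. The group $[\Gamma,\Gamma] \cap \Gamma_1$ contains it with finitely generated abelian quotient, and has finite index in $[\Gamma,\Gamma]$. This proves (a).

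(b) A non-elementary action of $\Gamma$ restricts to a non-elementary action of $\Gamma_1$, which we may assume to be minimal. By the theorem of Gromov and Schoen \cite{gs} (see also \cite{py}), there is a holomorphic fibration of $X$ onto a hyperbolic orbifold $\Lambda \backslash \D$ such that the action factors through $\Gamma_1 \to \Lambda$. Since $n \geq 17$, Table \ref{table} shows that $\Lambda$ is a triangle group. Cocompact triangle groups have property (FA) \cite[I.6]{serre}, which is a contradiction.

Finally, consider an elementary action of the finitely generated group $\Gamma$ with no fixed point. If it fixes an end, translation towards this end defines a non-zero homomorphism $\Gamma \to \Z$. If it preserves a line, then $\Gamma$ acts on this line through $\Z$ or the infinite dihedral group.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item Let $X$ be a smooth compact congruence ball quotient of dimension $n \geq 5$. By the Castelnuovo--de Franchis theorem, Theorem \ref{thm main} says that $\alpha \wedge \beta \neq 0$ for \emph{every} pair of linearly independent holomorphic $1$-forms on $X$. The non-vanishing results for cup products discussed in \cite[Section 3]{bc} require one of the classes to be replaced by a Hecke translate.
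\item The congruence hypothesis cannot be removed from the genus bounds in dimensions $2$ and $3$, by the examples of Livné and Deraux.
\item This hypothesis enters only through (\ref{gap}). The proof of (\ref{gap}) in \cite{bc} rests on the endoscopic classification of Arthur and C.~P.~Mok for quasi-split groups, and our results inherit that dependence. The Ramanujan conjecture is not assumed.
\end{enumerate}
\end{remarks}

\section{Further questions}\label{questions}

For $n \geq 3$ the bound (\ref{gap}) is attained \cite[Section 2]{bc}, so a better uniform spectral gap is not available. For $n=2$, the Ramanujan conjecture would replace $21/25$ by $1$, and the proof of Proposition \ref{pro area} would then give $g \leq 23$. We do not claim that $35$, or any entry in the last column of Table \ref{table}, is optimal.

\begin{question}
What is the largest genus of a curve dominated by a congruence quotient of $\B^2$? What is the largest dimension of a congruence ball quotient dominating a hyperbolic orbifold?
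\end{question}

\begin{question}
Do the congruence ball quotients of dimension $n \geq 2$ which dominate a hyperbolic orbifold come from finitely many CM fields $E$?
\end{question}

\begin{question}
Can a lattice in $\PU(n,1)$ with $n \geq 5$, not assumed to be a congruence lattice, map onto a non-abelian free group? If it is torsion-free and cocompact, Theorem \ref{thm comparison} and (\ref{yangyau}) show that the quotient must satisfy $\lambda_1<4$.
\end{question}

\end{document}
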